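\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Vol}{Vol}
\newcommand{\PP}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cO}{\mathcal O}

\begin{document}
\title{The partial $C^0$-estimate under a scalar curvature lower bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a uniform lower bound for the Bergman kernels of polarized K\"ahler surfaces with bounded volume, a Sobolev inequality, and scalar curvature bounded from below. Their Kodaira embeddings subconverge in a Hilbert scheme to normal surfaces with quotient singularities. This removes the constant scalar curvature equation from a theorem of Zhang and Zhou, and answers their question on the partial $C^0$-estimate. We show that both statements fail in every dimension $n\geq3$.
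\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A polarized K\"ahler manifold is a compact complex manifold $X$ with a Hermitian holomorphic line bundle $(L,h)$ whose curvature $\omega=\sqrt{-1}\Theta_h$ is a K\"ahler form. Given $V,C_S>0$ and $q>1$, let $\cS(n,q,V,C_S)$ be the class of those of dimension $n$ that satisfy
\begin{equation}\label{class}
L^n\le V,\qquad S_\omega\geq-1,\qquad
\|f\|_{L^{2q}}^2\le C_S\big(\|\partial f\|_{L^2}^2+\|f\|_{L^2}^2\big)\quad\text{for } f\in W^{1,2}(X).
\end{equation}
Here $S_\omega$ is the scalar curvature. The Euclidean exponent is $q=n/(n-1)$, and smaller values of $q$ give weaker hypotheses. An $L^2$-orthonormal basis $\{s_a\}$ of $H^0(X,kL)$ defines the Bergman kernel $\rho_k=\sum|s_a|^2$ and the Kodaira map $T_k$.

\subsection{Main results}

\begin{theorem}\label{main}
There are $k_0\in\mathbb N$ and $b>0$, depending only on $q,V,C_S$, with the following properties.
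\begin{enumerate}
\item For every $X\in\cS(2,q,V,C_S)$, the map $T_{k_0}$ is an embedding and $\inf_X\rho_{k_0}\geq b$.
\item Every sequence $X_j\in\cS(2,q,V,C_S)$ has a subsequence for which $T_{k_0}(X_j)$ converges in a Hilbert scheme to a normal surface $Z$ with quotient singularities.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{GH}
Suppose in addition that $X_j$ converges to a polarized K\"ahler orbifold $(X_\infty,L_\infty)$ with isolated singularities, with smooth convergence of all the data on compact subsets of the regular locus. Then $(X_\infty,k_0L_\infty)\cong(Z,\cO(1))$.
\end{corollary}

The closest earlier result is due to Zhang and Zhou \cite[Theorem 1.1]{ZZ}. They assume that $q=2$ and that $S_\omega$ is \emph{constant} and bounded. Orbifold limits then exist by Tian--Viaclovsky \cite{TV}, and an analysis of the bubble tree shows that they are limits in a Hilbert scheme. Corollary \ref{GH} contains this theorem. The lower bound for $\rho_{k_0}$ is left open in \cite[\S8.1]{ZZ}, and Theorem \ref{main}(1) settles that question. We assume no equation for the metric, no upper bound on the scalar curvature, and no integral bound on the curvature.

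A lower bound for the Bergman kernel is known as a partial $C^0$-estimate, following Tian \cite{Tian}. For non-collapsed manifolds with arbitrary polarizations, it was proved by Donaldson--Sun \cite{DS} under a two-sided Ricci bound and by Liu--Sz\'ekelyhidi \cite{LS} under a lower Ricci bound. See \cite{KZ,GSS} for refinements and for singular spaces. Theorem \ref{main} says that on surfaces the scalar curvature can take the place of the Ricci curvature. The next theorem shows that the restriction to surfaces is necessary.

\begin{theorem}\label{counter}
For each $n\geq3$ there are a polarized manifold $(X,L)$ and a sequence of metrics on $L$, all in one class $\cS(n,\frac n{n-1},V,C_S)$, such that $\inf_X\rho_k\to0$ for every fixed $k$. For each large $k$, no subsequence of the images $T_k(X)$ converges in the Hilbert scheme to a normal variety.
\end{theorem}

A positive statement survives in dimensions three and four if $L$ is replaced by an adjoint bundle. For $k\geq n+2$ the bundle $K_X+kL$ is ample. By the Aubin--Yau theorem there is a unique K\"ahler metric $\omega_k\in2\pi c_1(K_X+kL)$ with
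\begin{equation}\label{twisted}
\Ric(\omega_k)=-\omega_k+k\omega .
\end{equation}
Up to scaling, this is the continuity path of La Nave--Tian \cite{LT}.

\begin{theorem}\label{diam}
If $n\le4$, $k\geq n+2$ and $X\in\cS(n,q,V,C_S)$, then $\operatorname{diam}(X,\omega_k)\le C(k,q,V,C_S)$. Consequently the partial $C^0$-estimate holds for $(X,K_X+kL,\omega_k)$, and the corresponding embeddings subconverge to normal varieties.
\end{theorem}

\subsection{Ideas of the proof}
The metrics in \eqref{class} have no known regularity theory, so we compare them with the metrics $\omega_k$, whose Ricci curvature is bounded below. Jiang \cite{Jiang} used the K\"ahler--Ricci flow for a similar purpose on Fano manifolds. An estimate of Agmon type converts the Sobolev inequality of $\omega$ into a diameter bound for $\omega_k$. Then \cite{LS} gives a normal limit $Y_k$ for each $k$.

For surfaces the $Y_k$ are all birational, and the metrics $h_j$ converge to a singular metric on their common open subset. We record its singularities on all birational models, in the spirit of \cite{BFJ}. Intersection theory shows that only finitely many boundary curves carry positive area. The remaining curves are removable singularities for subsolutions of the Laplace equation. Since $S_\omega\geq-1$, the logarithm of the norm of a holomorphic $2$-form is such a subsolution. This forces the curves to contract to rational singularities, and Riemann--Roch completes the proof.

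The example in Theorem \ref{counter} uses the mechanism of Zariski's non-finitely generated section ring \cite{Zar}. Its relevance to limits of K\"ahler metrics was pointed out by Donaldson \cite{Don}. The work lies in constructing a Stein bubble with positive scalar curvature and positive first Betti number.

\subsection{Outline of the paper}
Section \ref{prelim} collects background, and Section \ref{tke} proves Theorem \ref{diam}. Sections \ref{limit}--\ref{flat} prove Theorem \ref{main} and Corollary \ref{GH}. Section \ref{example} proves Theorem \ref{counter}, and Section \ref{discussion} lists what remains open.

\subsection*{Notation and conventions}
We write $dd^c=\sqrt{-1}\partial\bar\partial$, $\Delta=\tr_\omega dd^c$, $S_\omega=\tr_\omega\Ric(\omega)$ and $|\partial f|^2=\frac12|\nabla f|^2$. Norms are taken with respect to $\omega^n$. Plurisubharmonic is abbreviated to psh, and $\log|z|^2$ has Lelong number one. The relation $A\asymp B$ means that $A/B$ and $B/A$ are uniformly bounded. We pass to subsequences without relabelling.

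\section{Preliminaries}\label{prelim}

\subsection{Boundedness}
The bound $S_\omega\geq-1$ gives $K_X\cdot L^{n-1}\le L^n/n$, and $K_X+(n+1)L$ is nef. By \cite{KoMa}, the pairs $(X,L)$ in $\cS(n,q,V,C_S)$ form a bounded family. Replacing $L$ by a fixed power changes only the constants in \eqref{class}, so we may assume that $L$ is very ample. A holomorphic section $s$ of $kL$ satisfies $\Delta|s|\geq-\frac{nk}2|s|$, and Moser iteration gives
\begin{equation}\label{moser}
\sup_X|s|\le C_k\|s\|_{L^2}.
\end{equation}

\subsection{Lower Ricci bounds}
We use \cite[Theorems 1.1 and 1.2]{LS}, with the embeddings constructed as in \cite[\S4]{DS}.

\begin{theorem}\label{LSthm}
Consider polarized K\"ahler manifolds $(X,A,\eta)$ of dimension $n$ with $\Ric(\eta)>-\eta$ and diameter at most $D$. There are $m,C$, depending only on $n,D$, such that $mA$ is very ample and $C^{-1}\le\rho_m\le C$. Every sequence of images $T_m(X)$ subconverges as cycles, with multiplicity one, to a normal variety.
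\end{theorem}

The volume lower bound required in \cite{LS} follows from $A^n\geq1$. By Hironaka's lemma \cite[III.9.12]{Har}, the convergence also takes place in the Hilbert scheme. In particular it is smooth over the regular locus of the limit.

\subsection{Quasi-psh functions on converging varieties}

\begin{lemma}\label{compact}
Let smooth $X_j\subset\PP^N$ converge in the Hilbert scheme to a normal variety $Y$. Let $\chi_j$ be $\omega_{FS}$-psh on $X_j$ with $\sup\chi_j=0$. Then $\{\chi_j\}$ is precompact in $L^1_{loc}(Y^{\rm reg})$. If $\eta_j=\omega_{FS}+dd^cv_j$ are K\"ahler forms with $v_j$ uniformly bounded, then $\int|\chi_j|\eta_j^n$ is bounded. In particular, $\eta_j^n$ gives uniformly small mass to small neighborhoods of any proper subvariety of $Y$.
\end{lemma}

\begin{proof}
Choose a linear projection $\pi$ to $\PP^n$ whose center misses $Y$. After changing potentials by bounded functions, we may replace $\omega_{FS}$ by $\pi^*\omega_{\PP^n}$. The maximum of $\chi_j$ over the fibers of $\pi$ is $\omega_{\PP^n}$-psh with bounded supremum, so it is bounded in $L^1$.

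Take a ball over which $Y$ is unramified. Along no subsequence can $\chi_j$ tend to $-\infty$ on all sheets over this ball. Since $Y^{\rm reg}$ is connected, precompactness follows. The sum of $\chi_j$ over the fibers is then bounded in $L^1$ on the ball, and hence on $\PP^n$. This bounds $\int|\chi_j|\pi^*\omega_{\PP^n}^n$, and the Chern--Levine--Nirenberg inequality bounds $\int|\chi_j|\eta_j^n$. For the last assertion, apply this to a multiple of $\log|Q|^2$, where $Q$ is a homogeneous polynomial that does not vanish identically on $Y$.
\end{proof}

\section{Twisted K\"ahler--Einstein metrics}\label{tke}

Put $F_k=\log(\omega_k^n/\omega^n)$. Equation \eqref{twisted} gives $\Delta F_k=S_\omega+\tr_\omega\omega_k-nk$, so
\begin{equation}\label{F}
\tr_\omega\omega_k\le\Delta F_k+nk+1 .
\end{equation}

\begin{lemma}\label{volumes}
If $l\geq k$, then $\omega_k^n\le\omega_l^n$. Moreover $(k+1)^{-n}\omega_k^n\le\omega^n$, and the difference of these two measures has mass at most $C/k$.
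\end{lemma}

\begin{proof}
We have $dd^c(F_l-F_k)=\omega_l-\omega_k-(l-k)\omega$. At a minimum of $F_l-F_k$ this gives $\omega_l\geq\omega_k$, so $F_l\geq F_k$ everywhere. At a maximum of $F_k$, \eqref{F} and the arithmetic--geometric mean inequality give $e^{F_k}\le(k+1)^n$. Finally $(K_X+kL)^n=k^nL^n+O(k^{n-1})$ uniformly in $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{diam}]
Fix $\sqrt7<\alpha<\sqrt8$ and put $\sigma=\alpha^2/8<1$. Given $x\in X$, let $\psi=-\alpha\,d_{\omega_k}(x,\cdot)$ and $u=F_k+\psi$. Then $|\partial\psi|^2_\omega\le4\sigma\tr_\omega\omega_k$. Multiply \eqref{F} by $e^u$ and integrate by parts against $\omega^n$:
\[
\int e^u\big(\tr_\omega\omega_k+|\partial u|^2\big)\le(nk+1)\int e^u+\int e^u\operatorname{Re}\langle\partial u,\partial\psi\rangle .
\]
Since $|\langle\partial u,\partial\psi\rangle|\le\sigma|\partial u|^2+\tr_\omega\omega_k$, the trace terms cancel. Thus $f=e^{u/2}$ satisfies $\|\partial f\|_{L^2}\le C\|f\|_{L^2}$. The Sobolev inequality gives $\|f\|_{L^{2q}}\le C\|f\|_{L^2}$.

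On the other hand $f^2\omega^n=e^\psi\omega_k^n$. Let $B_r$ be the $\omega_k$-ball of radius $r$ about $x$. Since $\Ric(\omega_k)>-\omega_k$, the Bishop--Gromov inequality gives
\[
\Vol_{\omega_k}(B_r)\le Ce^{r\sqrt{2n-1}}\Vol_{\omega_k}(B_1)\qquad(r\geq1).
\]
As $\sqrt{2n-1}<\alpha$, there is a uniform $R$ such that $B_R$ carries half of $\int f^2\omega^n$. H\"older's inequality now yields $\int_{B_R}\omega^n\geq c>0$. This holds for every $x$, and the total $\omega$-volume is bounded. Hence the number of disjoint $\omega_k$-balls of radius $R$ is bounded, and so is the diameter. The last assertion follows from Theorem \ref{LSthm}, applied to the metric $h^k\otimes(\omega_k^n)^{-1}$ on $K_X+kL$, whose curvature is $\omega_k$.
\end{proof}

\section{The limit polarization}\label{limit}

Until the end of Section \ref{flat}, fix a sequence $(X_j,L_j,\omega_j)\in\cS(2,q,V,C_S)$. We may assume that $d=L_j^2$, $\kappa=K_{X_j}\cdot L_j$, $K_{X_j}^2$, $\chi(\cO_{X_j})$ and $b_2(X_j)$ are independent of $j$. Write $\omega_{k,j}$ for the solution of \eqref{twisted} on $X_j$. By Theorem \ref{diam} and a diagonal argument, for every $k\geq4$ the embeddings $\Phi_{k,j}$ defined by $m_k(K_{X_j}+kL_j)$ converge to a normal surface $Y_k$. The form $m_k\omega_{k,j}$ has a bounded potential relative to $\Phi_{k,j}^*\omega_{FS}$, so Lemma \ref{compact} applies to it.

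\subsection{Convergence of potentials}
Choose $e_j\in H^0(X_j,L_j)$ with $\sup|e_j|=1$, and set $\phi_j=-\log|e_j|^2\geq0$. Let $z=(z_1,z_2)$ be affine coordinates of a linear projection that is finite on $Y_4$. Choose an affine open set $U\subset Y_4^{\rm reg}$ on which $z$ is \'etale, and which misses the limit of the curves $\Phi_{4,j}(\{e_j=0\})$. Any smaller affine open set would serve equally well.

For large $j$, each relatively compact open subset of $U$ embeds holomorphically in $X_j$: send a point to the nearby point with the same $z$. We suppress these embeddings. Put $\Omega=dz_1\wedge dz_2$ and $|\Omega|^2=\Omega\wedge\bar\Omega$. Write the sections defining $\Phi_{k,j}$ as $f_{a,j}(\Omega\otimes e_j^k)^{m_k}$, and let $\psi_{k,j}=m_k^{-1}\log\sum_a|f_{a,j}|^2$. The partial $C^0$-estimate for $\omega_{k,j}$ reads
\begin{equation}\label{volform}
\omega_{k,j}^2\asymp e^{\psi_{k,j}-k\phi_j}|\Omega|^2,
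\end{equation}
with constants that depend only on $k$.

\begin{lemma}\label{conv}
Along a subsequence the following hold.
\begin{enumerate}
\item The $\phi_j$ are locally bounded on $U$ and converge in $L^1_{loc}$ to a psh function $\phi\geq0$.
\item The $f_{a,j}$ converge locally uniformly to regular functions $f_a$ on $U$ without common zeros. They define a birational morphism $\Phi_k:U\to Y_k$.
\item For each $\epsilon>0$ there is a compact $\Gamma\subset U$ with $\int_{X_j\setminus\Gamma}\omega_j^2<\epsilon$ for all large $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fix $k$. For some $r$ independent of $j$, there is a nonzero section $\sigma_j$ of $\Phi_{k,j}^*\cO(r)-L_j$. Both $\log|\sigma_je_j|_{FS}^2$ and $\phi_j+\log|\sigma_je_j|^2_{FS}$ are $r\omega_{FS}$-psh. Lemma \ref{compact} gives constants $c_{k,j}$ such that $\int|\phi_j-c_{k,j}|\omega_{k,j}^2$ is bounded and $\phi_j-c_{k,j}$ is precompact in $L^1_{loc}(Y_k^{\rm reg})$.

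By \eqref{moser}, $\int e^{-\phi_j}\omega_j^2\geq c>0$. By Lemma \ref{volumes}, a similar bound holds for $\omega_{k,j}^2$ once $k$ is large. For this $k$, the $c_{k,j}$ are therefore bounded. Then $\int\phi_j\omega_{4,j}^2\le\int\phi_j\omega_{k,j}^2\le C$, so the $c_{4,j}$ are bounded too. This proves (1).

(2) By (1) and \eqref{volform}, the $f_{a,j}$ are locally bounded in $L^{2/m_k}$, so they subconverge. Their graphs have bounded degree, so the limits are regular functions.

For $k=4$, the $f_a$ are the homogeneous coordinates of $U$ multiplied by a limit of nowhere vanishing functions. This limit is not identically zero, because $\omega_{4,j}^2$ does not concentrate near $Y_4\setminus U$. By Hurwitz's theorem it has no zeros. For general $k$, the inequality $\omega_{k,j}^2\geq\omega_{4,j}^2$ gives $\psi_{k,j}\geq\psi_{4,j}-C_k$, so there are no common zeros.

The same inequality and Lemma \ref{compact} show that $\Phi_k(U)$ is not contained in a curve. If $\Phi_k$ had degree at least two, two disjoint pieces of $\Phi_{k,j}(X_j)$ would converge to the same open subset of $Y_k$. This contradicts multiplicity one.

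(3) For each $\omega_{k,j}^2$ the assertion follows from (2) and Lemma \ref{compact}. Now use Lemma \ref{volumes} with $k$ large.
\end{proof}

Put $\psi_k=\lim_j\psi_{k,j}$. From \eqref{volform} and Lemma \ref{volumes} we obtain
\begin{equation}\label{mono}
\int_Ue^{\psi_k-k\phi}|\Omega|^2<\infty,\qquad (l-k)\phi\le\psi_l-\psi_k+C_{k,l}\quad(l>k).
\end{equation}

\subsection{Divisors at infinity}
A \emph{model} is a smooth projective surface $W$ containing $U$ as an open subset. A \emph{boundary curve} is a component $F$ of $W\setminus U$ for some model, identified with its strict transforms. Let $z_F$ be a local equation of $F$, and $|s_F|\le1$ the norm of its defining section in a smooth metric. We represent $K_W$ by the divisor of $\Omega$.

By \eqref{mono}, $\phi$ has logarithmic growth. So there are unique real numbers $P_F$ such that $\phi+\sum P_F\log|z_F|^2$ extends locally to a psh function on $W$ whose curvature has no mass on the boundary curves. This curvature current $T_W$ represents $2\pi c_1(P_W)$, where $P_W=\sum P_FF$. It has no divisorial part, so $P_W$ is nef. Also
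\begin{equation}\label{growth}
\phi\le-\sum P_F\log|s_F|^2+C_W .
\end{equation}
Let $m(y)$ be the Lelong number of $T_W$ at $y$. If $\pi:W'\to W$ blows up a boundary point $y$, with exceptional curve $E$, then $P_{W'}=\pi^*P_W-m(y)E$. Thus $P_W^2$ decreases by $m(y)^2$, and $K_W\cdot P_W$ increases by $m(y)$. For $y'\in E$ we have $m(y')\le P_{W'}\cdot E=m(y)$.

Let $A_{k,W}$ be the boundary divisor with coefficients $-m_k^{-1}\min_a\ord_Ff_a$. We say that $W$ \emph{dominates} $Y_k$ if $\Phi_k$ extends to a morphism on $W$. In that case we write $A_k$ for $A_{k,W}$, and $m_kA_k\sim\Phi_k^*\cO(1)$. Since $Y_k$ has the Hilbert polynomial of $\Phi_{k,j}(X_j)$,
\begin{equation}\label{Ak}
A_k^2=k^2d+2k\kappa+K_{X_j}^2,\qquad K_W\cdot A_k=k\kappa+K_{X_j}^2 .
\end{equation}
Define numbers $\beta_k(F)$ by
\begin{equation}\label{beta}
K_W+kP_W=A_{k,W}+\sum_F(\beta_k(F)-1)F .
\end{equation}
By \eqref{mono} and \eqref{growth}, $\beta_k(F)$ is positive and non-increasing in $k$. In particular, on a model dominating $Y_4$ and $Y_k$,
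\begin{equation}\label{eff}
A_k-A_4-(k-4)P_W\ \text{ is effective and supported on the boundary.}
\end{equation}
So $A_k$ is positive on every curve that meets $U$. By Zariski's main theorem, $\Phi_k$ identifies $U$ with an open subset of $Y_k$.

\begin{lemma}\label{integral}
If $F$ is a component of $Y_k\setminus U$, then $\beta_k(F)\le1$ and $P_F+\frac{1-\beta_k(F)}k\in\mathbb Z$.
\end{lemma}

\begin{proof}
Take a small bidisc about a general point of $F$, with coordinates $w_1,w_2$ given by a linear projection. Embed it in $X_j$ as before. One of the sections defining $\Phi_{k,j}$, say the one with $a=0$, has no zeros there in the limit. By extracting roots, write it as $(dw_1\wedge dw_2\otimes e_j'^{\,k})^{m_k}$, where $e_j'$ is a frame of $L_j$.

The functions $g_j=e_j/e_j'$ are holomorphic, and $g_j^{km_k}=(dw_1\wedge dw_2/\Omega)^{m_k}/f_{0,j}$ converges away from $F$. By the maximum principle, $g_j$ subconverges to a holomorphic function $g\not\equiv0$. For the same reason, the psh functions $-\log|e_j'|^2=\phi_j+\log|g_j|^2$ are bounded above near $F$. So $\phi'=\phi+\log|g|^2$ is psh across $F$. Let $\nu\geq0$ be its generic Lelong number along $F$. Then $P_F=\ord_Fg-\nu$. Also $e^{\psi_k-k\phi}|\Omega|^2\asymp e^{-k\phi'}|dw_1\wedge dw_2|^2$, which gives $\beta_k(F)=1-k\nu$.
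\end{proof}

\begin{lemma}\label{numbers}
We have $\inf_WP_W^2=d$, and $K_W\cdot P_W\le\kappa$ for all $W$. If $W$ dominates $Y_k$, then $A_k\cdot P_W\geq kd+\kappa-C/k$, with $C$ independent of $k$ and $W$.
\end{lemma}

\begin{proof}
Fix $W$. Since $0<\beta_k\le\beta_4$, we have $A_{k,W}/k\to P_W$. The divisor $A_{k,W}$ is the push-forward of the nef divisor $A_k$ from a higher model $W'$. Hence $A_{k,W}^2\geq A_k^2$ and $K_W\cdot A_{k,W}\le K_{W'}\cdot A_k$. Using \eqref{Ak} and letting $k\to\infty$, we get $P_W^2\geq d$ and $K_W\cdot P_W\le\kappa$.

By \eqref{eff} and nefness, $A_k^2\geq(k-4)^2P_W^2$ on models dominating $Y_4$ and $Y_k$. So $\inf P_W^2=d$. Finally, the Hodge index theorem gives $A_k\cdot P_W\geq(dA_k^2)^{1/2}\geq kd+\kappa-C/k$.
\end{proof}

\subsection{Essential and null curves}
Put $\ell(F)=\inf_WP_W\cdot F\geq0$, where $W$ runs over the models containing $F$. Call $F$ \emph{essential} if $\ell(F)>0$, and \emph{null} otherwise.

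\begin{proposition}\label{finite}
Each $Y_k$ has quotient singularities. There are finitely many essential curves. There is $k_1$ such that, for $k\geq k_1$, every essential curve $F$ is a curve on $Y_k$ and satisfies $\beta_k(F)=1$ and $P_F\in\mathbb Z$.
\end{proposition}

\begin{proof}
On a model dominating $Y_k$, put $B=\sum(1-\beta_k(F))F$. Then $K_W+kP_W+B$ is numerically trivial over $Y_k$. The coefficients of $B$ are less than $1$, and its non-exceptional part is effective by Lemma \ref{integral}. Since $P_W$ is nef, the negativity lemma shows that each exceptional curve $F$ has log discrepancy at least $\beta_k(F)>0$ over $Y_k$, in the numerical sense. So $Y_k$ is log terminal and $\mathbb Q$-factorial, and its singularities are quotient singularities \cite[\S\S4.1--4.2]{KM}.

We claim that $\ell(F)\le2/k$ if $F$ is exceptional over $Y_k$. Let $W$ be the minimal resolution. Here $K_W$ is relatively nef, so the negativity lemma gives $B\geq0$. If $F\subset W$ is exceptional, then
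\[
kP_W\cdot F=-(K_W+B)\cdot F\le-(K_W+F)\cdot F\le2 .
\]
If $E$ arises by blowing up $y\in W\setminus U$, then $0<\beta_k(E)=2-\mult_yB-km(y)$, so $m(y)<2/k$. The numbers $m$ do not increase at infinitely near points. This proves the claim, and so each essential curve lies on $Y_k$ for all large $k$.

Choose smooth very ample curves in $Y_k^{\rm reg}$ whose classes form a basis of the N\'eron--Severi space. A neighborhood of their union embeds smoothly in $X_j$ for large $j$, preserving intersection numbers. Hence the Picard number of $Y_k$ is at most $b_2(X_j)$. On any model, the kernel of $\bigoplus\mathbb QF\to H^2(W,\mathbb Q)$ has dimension at most $b_1(U)$. It follows that $Y_k\setminus U$ has at most $b_2(X_j)+b_1(U)$ components. This bound is independent of $k$, so it also bounds the number of essential curves.

Finally, Lemma \ref{integral} shows that, for essential $F$, the number $P_F$ is within $1/k$ of an integer for all large $k$. So $P_F\in\mathbb Z$, and the same lemma gives $\beta_k(F)=1$.
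\end{proof}

For $k\geq k_1$ and $W$ dominating $Y_k$, intersecting \eqref{beta} with $P_W$ gives
\begin{equation}\label{identity}
\sum_{F\ {\rm null}}(\beta_k(F)-1)\,P_W\cdot F=K_W\cdot P_W+kP_W^2-A_k\cdot P_W .
\end{equation}

\begin{lemma}\label{flux}
Given $\epsilon>0$, for every large $k$ and every sufficiently high model $W$ with normal crossing boundary,
\[
\sum_{F\ {\rm null}}\beta_k(F)\,P_W\cdot F<\epsilon .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{numbers}, the right side of \eqref{identity} is at most $k(P_W^2-d)+C/k$. This is less than $\epsilon/2$ if we first take $k$ large and then $W$ high.

It remains to bound $\sum_{F\,{\rm null}}P_W\cdot F$. For null $F$, further blow-ups make $P_W\cdot F$ arbitrarily small. Each blown-up point $y$ lies on the strict transforms of at most two components of $W\setminus U$. It therefore lowers the sum by at most $2m(y)$, while raising $K_W\cdot P_W$ by $m(y)$. Consequently
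\[
\sum_{F\ {\rm null}}P_W\cdot F\le2\Big(\sup_{W'}K_{W'}\cdot P_{W'}-K_W\cdot P_W\Big).
\]
The supremum is at most $\kappa$, so the right side is small for high $W$.
\end{proof}

\section{Removing the null curves}\label{remove}

We now use the scalar curvature bound a second time.

\begin{proposition}\label{removable}
Let $k\geq k_1$, $0\le\lambda\le k$ and $m\in\mathbb N$. Let $W$ dominate $Y_k$, and let $\cV\subset W$ be a Euclidean open set containing all null curves on $W$. Let $f$ be meromorphic near $\overline\cV$, holomorphic on $U$, and nowhere identically zero. For boundary curves whose center meets $\overline\cV$, put
\[
\gamma(F)=1+\ord_F\Omega+\lambda P_F+\tfrac1m\ord_Ff .
\]
If $\gamma(F)\geq1$ for all such essential curves, then $|f|^{2/m}e^{-\lambda\phi}|\Omega|^2$ is integrable near $\overline\cV$. In particular $\gamma(F)>0$ for all such $F$.
\end{proposition}

\begin{proof}
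For $s\in[0,1]$ put
\[
\Psi_s=(1-s)\psi_k+\tfrac sm\log|f|^2,\qquad\lambda_s=(1-s)k+s\lambda,\qquad\theta_s=e^{\Psi_s-\lambda_s\phi}|\Omega|^2,
\]
and $\gamma_s=(1-s)\beta_k+s\gamma$. On essential curves $\gamma_s\geq1$. By \eqref{growth}, integrability of $\theta_s$ near $\overline\cV$ implies $\gamma_s>0$ on all curves under consideration. The main step is the following converse.

\smallskip
\noindent\textbf{Claim.} If $\gamma_s\geq0$ on all these curves, then $\theta_s$ is integrable near $\overline\cV$.
\smallskip

Define $u_j$ by $e^{u_j}\omega_j^2=e^{\Psi_s-\lambda_s\phi_j}|\Omega|^2$. Then
\begin{equation}\label{sub}
\Delta_{\omega_j}u_j\geq S_{\omega_j}-2\lambda_s\geq-2k-1 .
\end{equation}
For $l\geq k$, Lemma \ref{volumes} and \eqref{volform} give $u_j\le\Psi_s-\psi_{l,j}+(l-\lambda_s)\phi_j+C_l$. Let $W'$ dominate $W$ and $Y_l$. By \eqref{growth} and Hartogs' lemma,
\begin{equation}\label{upper}
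u_j\le C+\sum_{F\subset W'}\big(\gamma_s(F)-\beta_l(F)\big)\log|s_F|^2
\end{equation}
on any compact subset of $U$ near $\overline\cV$, for large $j$. The sum runs over curves whose center meets $\overline\cV$, and $C$ is independent of the compact subset.

Using Lemma \ref{conv}(3), fix a smoothly bounded compact set $\Gamma_0\subset U$ such that $D_j=X_j\setminus\Gamma_0$ has small volume. The term $\|\cdot\|_{L^2}^2$ in the Sobolev inequality can then be absorbed for functions supported in $D_j$. By Moser iteration, the solution of $\Delta\tau_j=-1$ on $D_j$ with zero boundary values satisfies $0\le\tau_j\le C$.

Apply \eqref{upper} with $l=k$ and $W'=W$. Only essential curves meet $\partial\cV$, so there is a constant $a$ with $u_j\le a-1$ on $\Gamma_0\cap\cV$ and near $\partial\cV$. Similarly $\theta_s\le C\theta_0$ near $\partial\cV$, so $\theta_s$ is integrable there.

Fix a compact set $\Gamma_1\subset U\cap\cV$ and $\epsilon>0$. Choose $l$ and $W'$ by Lemma \ref{flux}, and then $\delta>0$, so that
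\[
D=\sum_{F\ {\rm null}}\beta_l(F)F+\delta\sum_{\text{all }F}F\quad\text{satisfies}\quad P_{W'}\cdot D<\epsilon .
\]
Put $w=\log|s_D|^2$, and let $\Theta$ be the smooth form equal to $-dd^cw$ on $U$. Let $\chi$ be smooth, concave and non-decreasing, with $\chi(t)=t$ for $t\le-1$ and $\chi(t)=0$ for $t\geq1$. Set $b=\chi(w+R)$. For large $R$ we have $b=0$ on $\Gamma_1$. On $U$,
\[
-dd^cb=\chi'\Theta-\chi''\sqrt{-1}\,\partial w\wedge\bar\partial w .
\]
The right side extends to a smooth form on $W'$ cohomologous to $\Theta$. Its integral against $T_{W'}$ is therefore $(2\pi)^2P_{W'}\cdot D$. Adding $\chi'$ times a large fixed K\"ahler form on $W'$ gives a form $\Xi\geq0$ with $dd^cb\geq-\Xi$. The current $T_{W'}$ has no mass on the boundary, so for $R$ large
\begin{equation}\label{Xi}
\int_U\Xi\wedge dd^c\phi\le(2\pi)^2\epsilon .
\end{equation}

By \eqref{upper} and the assumption $\gamma_s\geq0$, we have $u_j+b\le C+R+\delta\sum\log|s_F|^2$. So we can choose a compact $\Gamma\subset U$ such that, for large $j$, $u_j+b<a$ near $\partial\Gamma\cap\cV$. Extend $v_j=(u_j+b-a)^+$ from $\Gamma\cap\cV$ to $X_j$ by zero. It vanishes on $\Gamma_0$, and by \eqref{sub} it satisfies weakly
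\[
\Delta v_j\geq-2k-1-h_j,\qquad h_j=1_\Gamma\tr_{\omega_j}\Xi .
\]
By \eqref{Xi} and the weak convergence $\omega_j\to dd^c\phi$, we have $\int h_j\omega_j^2\le C\epsilon$ for large $j$. Solve $\Delta g_j=-h_j$ on $D_j$ with zero boundary values. Then
\[
v_j\le(2k+1)\tau_j+g_j,\qquad\int_{D_j} g_j\,\omega_j^2=\int_{D_j} h_j\tau_j\,\omega_j^2\le C\epsilon .
\]
Hence $u_j\le a+C$ on $\Gamma_1$, outside a set of $\omega_j^2$-measure at most $C\epsilon$. These constants are independent of $\epsilon$ and $\Gamma_1$. On the exceptional set, \eqref{upper} with $l=k$ bounds $u_j$ in terms of $\Gamma_1$ alone. Therefore
\[
\int_{\Gamma_1}\theta_s=\lim_j\int_{\Gamma_1}e^{u_j}\omega_j^2\le e^{a+C}(2\pi)^2d+C(\Gamma_1)\epsilon .
\]
Letting $\epsilon\to0$ and then enlarging $\Gamma_1$ proves the claim.

\smallskip
Let $I$ be the set of $s\in[0,1]$ for which $\theta_s$ is integrable near $\overline\cV$. It contains $0$ by \eqref{mono}, and it is closed by the claim. Locally on $W$ we can write $\theta_s\asymp|g|^2e^{-\varphi_s}dV$, where $g$ is a high power of the product of the numerator of $f$ and the $z_F$. Here $\varphi_s$ is a combination of fixed negative psh functions, with coefficients that are affine in $s$ and positive for $s<1$. The strong openness theorem \cite{GZ} says that local integrability of $|g|^2e^{-\varphi}$ implies that of $|g|^2e^{-p\varphi}$ for some $p>1$. So $\max I<1$ is impossible, and $1\in I$.
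\end{proof}

\begin{proposition}\label{descend}
If $W$ dominates $Y_{k_1}$, then $m(y)=0$ for all $y\in W$. Thus $P_W$ is the pull-back of one nef divisor $P$ on all higher models, and $P^2=d$.
\end{proposition}

\begin{proof}
Since $\phi$ is locally bounded, we may assume $y\notin U$. For $\lambda\geq k_1$ the $\mathbb R$-divisor
\[
G=A_{k_1}+(\lambda-k_1)P_W=K_W+\lambda P_W+B,\qquad B=\sum_{F\ {\rm null}}(1-\beta_{k_1}(F))F,
\]
is nef and big. It is therefore the sum of an ample divisor and an arbitrarily small multiple of a fixed effective divisor. So there are $m$ and a rational function $f$ such that $D=G+\frac1m\operatorname{div}f$ is effective and $\mult_yD\le1$.

The function $f$ is regular on $U$, and $\gamma\geq1$ on essential curves. Apply Proposition \ref{removable} with $k\geq\lambda$ and $\cV$ an entire model. For the exceptional curve $E$ of the blow-up of $y$, it gives
\[
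0<\gamma(E)=2+\mult_y(D-B)-\lambda m(y).
\]
Since $B$ is independent of $\lambda$, letting $\lambda\to\infty$ gives $m(y)=0$. The equality $P^2=d$ follows from Lemma \ref{numbers}.
\end{proof}

The curves $C$ with $P\cdot C=0$ are finite in number, and they have negative definite intersection matrix. After shrinking $U$ and increasing $k_1$, we may assume that they are exactly the null curves on a model $W$ dominating $Y_{k_1}$. Grauert's criterion contracts them, giving $\pi:W\to Z$ with $Z$ a normal compact surface.

\begin{proposition}\label{Z}
The surface $Z$ has quotient singularities, $P_Z=\pi_*P$ is an ample $\mathbb Q$-Cartier Weil divisor, and $P=\pi^*P_Z$. If $lP_Z$ is Cartier, then $\chi(Z,lP_Z)=\chi(X_j,lL_j)$.
\end{proposition}

\begin{proof}
Let $\cV$ be the preimage of a union of small balls about the images of the null curves. A holomorphic $2$-form on a punctured ball pulls back to $f\Omega$, with $f$ meromorphic, and has no poles along essential curves. By Proposition \ref{removable} with $\lambda=0$ and $m=1$, it is square integrable. Laufer's criterion \cite{Lau} then says that the singularities of $Z$ are rational. In particular every Weil divisor is $\mathbb Q$-Cartier. Applying the proposition to a local generator of $mK_Z$ shows that all log discrepancies are positive. So $Z$ has quotient singularities.

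By Proposition \ref{finite}, $P_Z$ has integer coefficients. Since $P$ has degree zero on the null curves, $P=\pi^*P_Z$. The Nakai--Moishezon criterion shows that $P_Z$ is ample.

The left side of \eqref{identity} now vanishes. So Lemma \ref{numbers} gives $\kappa\geq K_W\cdot P=A_k\cdot P-kd\geq\kappa-C/k$ for all large $k$, that is, $K_W\cdot P=\kappa$. Both $Z$ and $Y_{k_1}$ have rational singularities, and $Y_{k_1}$ is a flat limit of the $X_j$. Hence $\chi(\cO_Z)=\chi(\cO_W)=\chi(\cO_{Y_{k_1}})=\chi(\cO_{X_j})$. Riemann--Roch on $W$ gives the last assertion.
\end{proof}

\section{Convergence in a flat family}\label{flat}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $l$ such that $lP_Z$ and all $lL_j$ are very ample Cartier divisors without higher cohomology. Write an orthonormal basis of $H^0(X_j,lL_j)$ as $g_{a,j}e_j^l$. By \eqref{moser}, $|g_{a,j}|^2\le Ce^{l\phi_j}$. So $g_{a,j}$ subconverges on $U$ to a holomorphic function $g_a$ with $|g_a|^2\le Ce^{l\phi}$. By \eqref{growth}, $g_a\in H^0(Z,lP_Z)$.

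The $g_a$ are linearly independent. Otherwise some sequence of sections of unit $L^2$-norm would tend to zero on compact subsets of $U$, contradicting \eqref{moser} and Lemma \ref{conv}(3). By Proposition \ref{Z} they form a basis, so they embed $Z$. Any limit of $T_l(X_j)$ in the Hilbert scheme contains this copy of $Z$ and has the same Hilbert polynomial. It therefore equals $Z$.

The function $-\log\rho_l=l\phi_j-\log\sum|g_{a,j}|^2$ is $\omega_{FS}$-psh on $T_l(X_j)$, and it is bounded on compact subsets of $U$. By Lemma \ref{compact} its supremum is bounded. Thus $\inf\rho_l\geq b'>0$ along the subsequence.

It remains to make the constants uniform. By taking powers of sections and using \eqref{moser}, we get $\inf\rho_{ml}\geq c^m$ along the subsequence, for some $c>0$ and all $m$. Hence no sequence in the class can satisfy $\inf\rho_{j!}<j^{-j!}$ for all $j$. So there are uniform $k_2$ and $b_2$ with $\rho_{k_2}\geq b_2$.

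For any sequence as above, the limits of orthonormal bases of $H^0(X_j,k_2L_j)$ are sections $g_a'$ of the Weil divisor $k_2P_Z$. They satisfy
\[
\sum|g_a'|^2\geq b_2e^{k_2\phi}\geq c\Big(\sum|g_a|^2\Big)^{k_2/l}.
\]
So their divisors have no common point, and $k_2P_Z$ is Cartier. The polarized normal surfaces $(Z,k_2P_Z)$ have finitely many Hilbert polynomials, so they form a bounded family \cite{Kol}. We may therefore take for $l$ a uniform multiple $k_0$ of $k_2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{GH}]
By \eqref{moser}, the orthonormal bases of $H^0(X_j,k_0L_j)$ subconverge to bounded holomorphic sections on $X_\infty^{\rm reg}$. These extend in the orbifold charts, and they have no common zero since $\rho_{k_0}\geq b$. They define a morphism $T:X_\infty\to Z$ with $T^*\cO(1)=k_0L_\infty$, which is therefore finite. Its degree is $L_\infty^2/d$, and this is at most $1$ by Fatou's lemma. Since $Z$ is normal, $T$ is an isomorphism.
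\end{proof}

\section{A counterexample in dimension three}\label{example}

Notation in this section is independent of Sections \ref{limit}--\ref{flat}. We first construct an asymptotically conical K\"ahler threefold with a global potential and positive scalar curvature. We then insert it into a compact manifold at smaller and smaller scales.

\subsection{An affine bundle over an elliptic curve}
Let $(\Sigma,\omega_\Sigma)$ be a flat elliptic curve, and $N$ a Hermitian line bundle of degree $-1$ with curvature $-\omega_\Sigma$. Choose a harmonic $N$-valued $(0,1)$-form $\alpha$ such that $|\alpha|^2$ has average $1$, and put $c_0=\max|\alpha|^2$. Choose $u_0>0$ on $\Sigma$ with $dd^cu_0=(1-|\alpha|^2)\omega_\Sigma$.

Let $M_\delta$ be the total space of $N$, with the complex structure whose local holomorphic sections solve $\bar\partial\zeta=\delta\alpha$. It is an affine bundle over $\Sigma$. Let $\zeta$ denote the tautological section and $D\zeta$ the $(1,0)$-part of its covariant derivative. Since $\alpha$ is harmonic, the function $u=|\zeta|^2+\delta^2u_0$ satisfies
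\begin{equation}\label{ddu}
dd^cu=\sqrt{-1}\,D\zeta\wedge\overline{D\zeta}+(|\zeta|^2+\delta^2)\,\omega_\Sigma .
\end{equation}
Multiplication by $t>0$ identifies $M_\delta$ with $M_{t\delta}$ and multiplies $u$ by $t^2$.

Suppose that $G(s,\Lambda)$ is a function for which
\[
H=-1/G_{\Lambda\Lambda}(u,\Lambda)>0,\qquad\omega_\Lambda=\Lambda\omega_\Sigma+dd^cG(u,\Lambda)>0\quad\text{on }M_\delta .
\]
On the pull-back of $N$ to $M_\delta$, with fiber coordinate $w$, define $\Lambda$ by $y:=\log|w|^2=-G_\Lambda$. Then $G+\Lambda y$ is a K\"ahler potential, with moment map $\Lambda$ and K\"ahler quotients $\omega_\Lambda$; compare \cite{PP}. Put $Q=\omega_\Lambda^2$. The volume form is proportional to $QH|d\log w|^2$, and the Laplacian on circle-invariant functions is $\Delta_{\omega_\Lambda}+Q^{-1}\partial_\Lambda QH\partial_\Lambda$. So the scalar curvature is
\begin{equation}\label{scal}
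S=S_{\omega_\Lambda}-\Delta_{\omega_\Lambda}\log H-Q^{-1}\partial_\Lambda^2(QH).
\end{equation}

\subsection{Positive scalar curvature}
For $x,\Lambda\geq0$ put $\mu=1+x+\Lambda$ and $\nu=x/\mu$. Let $a(\mu)$ solve $a''=1/\varphi$, where
\[
\varphi(\mu)=\frac{(\mu-1)^2}{12\mu}+\frac{c_0}{\mu^2}.
\]
Define
\[
\mathcal U=a(\mu)+\mu\big(\nu\log\nu+(2-\nu)\log(2-\nu)\big),\qquad G(s,\Lambda)=\sup_{x\geq0}\,(x\log s-\mathcal U).
\]
The function $\mathcal U$ is strictly convex, and $\mathcal U-x\log x$ is smooth. So the equation $\log s=\mathcal U_x$ gives a diffeomorphism $(x,\Lambda)\leftrightarrow(s,\Lambda)$ of $[0,\infty)^2$. Moreover $G$ is smooth on $[0,\infty)^2$, with $G_s>0$ and $G_{\Lambda\Lambda}<0$.

When $\delta=0$, the resulting metric is a piece of the Calabi ansatz over $\Sigma\times\PP^1$. Its base metrics are $(\mu-1)\omega_\Sigma+\mu\,\omega_{\PP^1}$, where $\omega_{\PP^1}$ has scalar curvature $1$, and its momentum profile is $\varphi$. Thus \cite{HS}, away from $\mu=1$,
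\begin{equation}\label{model}
S=\frac1\mu-\frac{(\mu(\mu-1)\varphi)''}{\mu(\mu-1)}=\frac1{2\mu}+\frac{2c_0}{\mu^4(\mu-1)} .
\end{equation}
Since $1/\varphi=12/\mu+O(\mu^{-2})$, with the corresponding bounds on derivatives, the functions
\begin{equation}\label{rescale}
\lambda^{-1}G(\lambda^{12}s,\lambda\Lambda)+12\Lambda\log\lambda
\end{equation}
converge smoothly on $[0,\infty)^2\setminus\{0\}$ as $\lambda\to\infty$. The limit defines a cone metric with $S=1/(2(x+\Lambda))$.

\begin{lemma}\label{psc}
For small $\delta>0$, we have $\omega_\Lambda>0$ and $S\geq c/\mu$ on $M_\delta\times[0,\infty)$, for some $c>0$.
\end{lemma}

\begin{proof}
First suppose that $\varrho=u+\Lambda$ is small. All error terms below are uniform in $\delta$. Put $g(\Lambda)=G_s(0,\Lambda)$ and $B=g\cdot(|\zeta|^2+\delta^2)+\Lambda\asymp\varrho$. By \eqref{ddu},
\[
\hat\omega:=\Lambda\omega_\Sigma+g\,dd^cu=g\sqrt{-1}\,D\zeta\wedge\overline{D\zeta}+B\,\omega_\Sigma .
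\]
Its scalar curvature satisfies
\[
S_{\hat\omega}=-\frac1B-\Delta_{\hat\omega}\log B\geq-\frac{1+g\,\Delta_{\hat\omega}|\zeta|^2}B\geq-\frac{2+c_0}B .
\]
After rescaling $\zeta$ by $\varrho^{-1/2}$, the metrics $\hat\omega/\varrho$ lie locally in a precompact family, and $\omega_\Lambda/\varrho$ differs from them by $O(\varrho)$ in $C^2$. So $\omega_\Lambda>0$ and $S_{\omega_\Lambda}=S_{\hat\omega}+O(1)$. Similarly $\Delta_{\omega_\Lambda}\log H=O(1)$.

Relative to $2\sqrt{-1}D\zeta\wedge\overline{D\zeta}\wedge\omega_\Sigma$, we have $Q=\Lambda Q_1+Q_2$, where
\[
Q_1=g+O(u),\qquad Q_2=g^2(|\zeta|^2+\delta^2)+O(u^2).
\]
These expansions may be differentiated in $\Lambda$. At $s=0$ we have $H=\varphi(\mu)$ and $g'/g=1/\mu-1/\varphi$. Hence $(gH)'/g=-(c_0+1)$ at $s=\Lambda=0$, and
\[
-Q^{-1}\partial_\Lambda^2(QH)=\frac{2(c_0+1)}B+O(1).
\]
By \eqref{scal}, $S\geq c_0/B-O(1)$. So $S\geq1$ where $\varrho\le\sigma$, for some $\sigma>0$ independent of $\delta$.

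Where $\varrho\geq\sigma$, rescale by \eqref{rescale} so that $\mu$ becomes comparable to $1$. The rescaled data form a precompact family, and $\delta$ is replaced by $\lambda^{-6}\delta$. For $\delta=0$, their scalar curvature is uniformly positive by \eqref{model}. The same is then true for small $\delta$.
\end{proof}

Fix such a $\delta$. The metric just constructed has a boundary at $\Lambda=0$. We close it by a K\"ahler cut, in the sense of \cite{BGL}, with a thin cap.

\begin{lemma}\label{cap}
For a large integer $p$, the function $G_p=G-\frac1p\Lambda\log\Lambda$ defines a complete K\"ahler metric of positive scalar curvature on $M=M_\delta\times_\Sigma N^p$. This metric satisfies the Euclidean Sobolev inequality.
\end{lemma}

\begin{proof}
Replacing $G$ by $G_p$ does not change $\omega_\Lambda$, and it replaces $H$ by $H_p=Hp\Lambda/(H+p\Lambda)$. Rescale so that $\mu\asymp1$. Then $H\asymp1$, $Q$ is uniformly non-degenerate, and both have bounded derivatives. Put $t=p/(H+p\Lambda)$. For large $p$, formula \eqref{scal} gives
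\[
S_p-S=\Delta_{\omega_\Lambda}\log(H+p\Lambda)+Q^{-1}\partial_\Lambda^2\Big(\frac{QH^2}{H+p\Lambda}\Big)\geq\frac{ct^3-Ct^2-Ct}p\geq-\frac{C'}p .
\]
By Lemma \ref{psc}, $S_p>0$ when $p$ is large.

The metric descends under $w\mapsto w^p\in N^p$. The function $v=|w^p|^2$ equals $\Lambda e^{1-pG_\Lambda}$, so $\Lambda$ is a smooth function of $(u,v)$, with $\partial\Lambda/\partial v>0$. The potential is
\[
\Phi(u,v)=G-\Lambda G_\Lambda+\Lambda/p .
\]
It is smooth, increasing in both variables, and strictly psh on all of $M$. By \eqref{rescale},
\[
\Phi^\lambda(s,v)=\lambda^{-1}\Phi(\lambda^{12}s,\lambda^{12p+1}v)
\]
converges smoothly away from the origin to a homogeneous function $\Phi^\infty$. This function defines a K\"ahler cone metric on the complement of the zero section in $N\oplus N^p$. So $M$ is complete and has one end, which is quasi-isometric to a cone over a compact manifold. Such a manifold satisfies the Euclidean Sobolev inequality; see \cite{Pac}.
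\end{proof}

\subsection{The compact examples}

\begin{proof}[Proof of Theorem \ref{counter}]
For $t\geq0$, let $X_t$ be the $\PP^1\times\PP^1$-bundle over $\Sigma$ that compactifies $M_t\times_\Sigma N^p$, and let $D$ be the divisor at infinity. Choose a flat unitary line bundle $\eta$ of infinite order on $\Sigma$, and put $L=\cO(D)\otimes\eta$. The $X_t$ form a smooth family, and the pairs $(X_t,L)$ with $t>0$ are all isomorphic.

The weight $\Phi_0=\log(1+u)+\log(1+v)$ defines a smooth metric on $L$. On $X_0$ its curvature is positive away from the zero section, which we also denote by $\Sigma$. Choose $\epsilon>0$ with $\epsilon\Phi^\infty<1$ on $\{\Phi_0\le3\}$. On $X_t$ with $t=\lambda^{-6}\delta$, use as weight a regularized maximum of $\epsilon\Phi^\lambda$ and $\Phi_0-1$ on $\{\Phi_0\le3\}$, and $\Phi_0-1$ elsewhere. For large $\lambda$ this defines a metric on $L$ with positive curvature $\omega^\lambda$.

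On $\{\Phi_0\le\frac12\}$, the metric $\omega^\lambda$ is isometric to a subset of $M$ rescaled by $\epsilon/\lambda$. Away from $\Sigma$ it converges smoothly as $\lambda\to\infty$. So its scalar curvature is uniformly bounded below. Lemma \ref{cap} and a fixed partition of unity give a uniform Sobolev inequality with $q=3/2$. Replacing $L$ by a fixed power, we obtain \eqref{class}.

Fix $k$, and let $s_\lambda$ be sections of $kL$ of unit $L^2$-norm. Near $\Sigma$ the weights are uniformly bounded and $L$ is the pull-back of a flat bundle of infinite order. By \eqref{moser} and elliptic estimates, $s_\lambda$ subconverges smoothly there to a section that is holomorphic on $X_0$. Its restriction to $\Sigma$ is zero, because a nontrivial line bundle of degree zero has no sections. Hence $\rho_k\to0$ along $\Sigma$.

Orthonormal bases subconverge to linearly independent sections of $kL$ on $X_0$. Their number grows like $k^3$, so for large $k$ they define a generically finite map. Suppose that $T_k(X_t)$ subconverged to a normal variety $Y$. Then $-\log\rho_k$ would stay bounded over an open subset of $Y^{\rm reg}$. By Lemma \ref{compact} it would be uniformly bounded above, which is false.

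For $n>3$, take the product with $\PP^{n-3}$ and its Fubini--Study metric. The Euclidean Sobolev inequality is equivalent to the bound $C\tau^{-n}$ for the heat kernel at times $\tau\le1$, so it passes to the product. Bergman kernels are multiplicative, and the preceding argument applies unchanged.
\end{proof}

\section{Discussions and questions}\label{discussion}

Theorems \ref{main} and \ref{counter} determine the dimensions in which \eqref{class} implies the partial $C^0$-estimate. Three related questions are not settled here.

First, the scalar curvature of the examples in Section \ref{example} is unbounded above. They therefore do not decide the following problem.

\begin{problem}
Does the partial $C^0$-estimate hold for non-collapsed polarized cscK manifolds of dimension at least three?
\end{problem}

A scalar-flat version of the metric in Lemma \ref{cap} would be a natural first step toward a negative answer.

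Second, for a general sequence in $\cS(2,q,V,C_S)$ we do not claim that the Gromov--Hausdorff limit is homeomorphic to $Z$. We identify the two only under the hypothesis of Corollary \ref{GH}.

Finally, the restriction $n\le4$ in Theorem \ref{diam} enters only through the inequality $\sqrt{2n-1}<\sqrt8$. We do not know whether the diameter bound holds in all dimensions.

\end{document}
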